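\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\HD}{\mathrm{HD}}
\DeclareMathOperator{\vol}{vol}

\title{Lower bounds for the $(p,q)$-theorem for convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $(p,q)$-theorem of Alon and Kleitman states that, for $p\ge q>d$, a finite family of convex sets in $\R^d$ in which every $p$ members include $q$ with a common point can be pierced by a bounded number $\HD_d(p,q)$ of points. The problem of estimating this number goes back to Hadwiger and Debrunner in 1957.

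We prove that $\HD_d(p,q)\ge p^{\frac{q-1}{q-d}}/(\log p)^{O(1)}$ for all fixed $q>d\ge2$. In particular, $\HD_d(p,d+1)\ge p^{d-o(1)}$. The exponent matches the one given by the fractional Helly theorem. We thereby determine, up to logarithmic factors, the best bound in the $(p,q)$-theorem for the fractional piercing number of arbitrary convex sets, and for the piercing number of polyhedra with boundedly many facets. The examples are random families of thin slabs.

We also settle a Ramsey-type conjecture of B\'ar\'any and Kalai on $q$-wise intersections of convex sets. We find the optimal exponent when $q>d$, and show that the conjecture fails when $q\le d$.
\end{abstract}

\section{Introduction}
All families in this paper are finite and consist of non-empty sets. We call a family \emph{intersecting} if some point belongs to all of its members. The \emph{piercing number} $\tau(\cF)$ of a family $\cF$ is the least size of a set of points meeting every member. By Helly's theorem, a family of convex sets in $\R^d$ has piercing number $1$ as soon as any $d+1$ or fewer of its members are intersecting.

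There are two classical ways to weaken this hypothesis. In the fractional Helly theorem~\cite{KL79,Kal84}, only an $\alpha$-fraction of the $(d+1)$-tuples are intersecting, and one finds a point in at least an $\frac{\alpha}{d+1}$-fraction of the sets. The other is the \emph{$(p,q)$-condition} of Hadwiger and Debrunner~\cite{HD57}, which requires an intersecting $q$-tuple among any $p$ members. Hadwiger and Debrunner conjectured that this condition bounds the piercing number, and Alon and Kleitman proved it.

\begin{theorem}[The $(p,q)$-theorem, \cite{AK92}]
Let $p\ge q>d$. The piercing numbers of the families of convex sets in $\R^d$ with the $(p,q)$-condition have a finite maximum, denoted by $\HD_d(p,q)$.
\end{theorem}

Finding the order of $\HD_d(p,q)$ is a central quantitative problem in the area; see~\cite[Section 2.6]{BK22}. We consider it for fixed $q>d\ge 2$ and large $p$. Implicit constants may depend on $d$ and $q$, logarithms are natural, and we write
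\[\gamma=\frac{q-1}{q-d}.\]

\subsection{Hadwiger--Debrunner numbers}
The \emph{fractional piercing number} $\tau^*(\cF)$ is the least total mass of a finitely supported measure that gives mass at least $1$ to each member of $\cF$. The known upper bounds on $\HD_d(p,q)$ are proved in two steps. The first step uses the fractional Helly theorem to bound $\tau^*$. Its best form is due to Keller, Smorodinsky and Tardos.

\begin{proposition}[\cite{KST18}]\label{prop:upper}
Every family $\cF$ of convex sets in $\R^d$ with the $(p,q)$-condition has $\tau^*(\cF)=O(p^{\gamma})$.
\end{proposition}

The second step passes from $\tau^*$ to $\tau$ by means of a weak $\varepsilon$-net. Rubin~\cite{Rub21,Rub22} constructed such nets of size $\varepsilon^{-a_d-o(1)}$, where $a_2=3/2$ and $a_d<d$ in general. Hence $\HD_d(p,q)\le p^{a_d\gamma+o(1)}$.

We know of two sources of superlinear lower bounds. One is arrangements of hyperplanes. Building on work of Balogh and Solymosi~\cite{BS18}, Keller and Smorodinsky~\cite{KS21} used lines to prove $\HD_2(p,q)\ge p^{1+\Omega(1/q)}$, with exponent $6/5-o(1)$ for $q=3$. In higher dimensions, the point sets of Suk and Zeng~\cite{SZ23} give, by duality, exponents below $2$. The other source is lower bounds for weak $\varepsilon$-nets, taken at $\varepsilon=q/p$. Such bounds were proved by Bukh, Matou\v{s}ek and Nivasch~\cite{BMN11}, and recently, with a polynomial gain, by Bhore, Browne and Zheng~\cite{BBZ26}. By Rubin's theorem, this route cannot give an exponent larger than $a_d$.

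Our main result is that the full exponent $\gamma$ of the first step is necessary.

\begin{theorem}\label{thm:main}
For all integers $q>d\ge2$ there is a constant $C$ such that, for all sufficiently large $p$,
\[\HD_d(p,q)\ge \frac{p^{\frac{q-1}{q-d}}}{(\log p)^{C}}.\]
In particular, $\HD_d(p,d+1)\ge p^{d}/(\log p)^C$.
\end{theorem}

For $q=d+1$ this exceeds the size of Rubin's weak $(1/p)$-nets by a power of $p$, in every dimension $d\ge2$. In the plane we now have $p^{2-o(1)}\le \HD_2(p,3)\le p^{3+o(1)}$.

The sets we use are very simple. A \emph{slab} is the closed region between two parallel hyperplanes.

\begin{theorem}\label{thm:slabs}
For all integers $q>d\ge2$ there is a constant $C$ such that, for all sufficiently large $n$, there is a family of $n$ slabs in $\R^d$ with the following properties.
\begin{itemize}
\item No point lies in more than $\log n$ of the slabs.
\item Every subfamily of at least $n^{1/\gamma}(\log n)^C$ slabs contains an intersecting $q$-tuple.
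\end{itemize}
\end{theorem}

\begin{rmk}\label{rmk:deduce}
The first property gives $\tau\ge\tau^*\ge n/\log n$. If $n=\lfloor p^\gamma/(\log p)^{\gamma(C+1)}\rfloor$ and $p$ is large, then the second property gives the $(p,q)$-condition. So Theorem~\ref{thm:slabs} implies Theorem~\ref{thm:main}.
\end{rmk}

We follow the scheme of Balogh and Solymosi~\cite{BS18}, in which a supersaturation statement is fed into the hypergraph container theorem and a random sample is taken at the end. It has also been carried out for point sets over finite fields~\cite{CLNZ23}. The new ingredient is to replace exact incidences by approximate ones, for which we can prove supersaturation with the optimal exponent (Lemma~\ref{lem:flat}).

\subsection{Optimality of the exponent}
Proposition~\ref{prop:upper} shows that the exponent in Theorem~\ref{thm:slabs} cannot be lowered. Moreover, for families of bounded VC-dimension, the $\varepsilon$-net theorem~\cite{HW87} gives $\tau=O(\tau^*\log(2\tau^*))$. Together with Remark~\ref{rmk:deduce}, this yields the following.

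\begin{cor}\label{cor:tight}
Fix $q>d\ge2$ and $k\ge2$. Among families in $\R^d$ with the $(p,q)$-condition, each of the following equals $p^{\gamma}$ up to a factor $(\log p)^{O(1)}$:
\begin{enumerate}[(i)]
\item the largest fractional piercing number of a family of convex sets;
\item the largest piercing number of a family of intersections of at most $k$ halfspaces.
\end{enumerate}
\end{cor}

Our starting point was the work of Chakraborti, Kim, Kim, Kim and Liu~\cite{CKKKL21}, who asked whether a $(p,d+1)$-condition improves the fractional Helly theorem. They built extremal families for that theorem whose largest intersecting subfamily has density $\beta$ and which satisfy the condition with $p$ about $d+1/\beta$. By Proposition~\ref{prop:upper}, one always needs $p=\Omega(\beta^{-1/d})$. Theorem~\ref{thm:slabs} reaches this limit up to a power of $\log(1/\beta)$. Its families are also extremal for the fractional Helly theorem up to such a factor, since the $(p,d+1)$-condition makes an $\Omega(p^{-d})$-fraction of their $(d+1)$-tuples intersecting.

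\subsection{Homogeneous subfamilies}
Call a family \emph{$q$-homogeneous} if either all or none of its $q$-tuples are intersecting. Let $r_{d,q}(n)$ be the largest $r$ such that any $n$ convex sets in $\R^d$ include a $q$-homogeneous subfamily of size $r$. B\'ar\'any and Kalai~\cite[Section 2.7]{BK22} conjectured that $r_{d,q}(n)$ grows at least like a positive power of $n$ whenever $q>1+\lceil d/2\rceil$. They record an observation of Keller and Smorodinsky that the exponent $1/(d+1)$ works for $q=d+1$. We show that this exponent is optimal, and decide all cases of the conjecture in dimension at least $2$.

\begin{theorem}\label{thm:ramsey}
Let $d\ge2$ and $q\ge3$.
\begin{enumerate}[(i)]
\item If $q>d$, then $r_{d,q}(n)$ equals $n^{\frac{q-d}{2q-d-1}}$ up to a factor $(\log n)^{O(1)}$.
\item If $q\le d$, then $r_{d,q}(n)=O(\log n)$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Organization.} In Section~\ref{sec:slabs} we state the supersaturation lemma and derive Theorem~\ref{thm:slabs} from it. The lemma is proved in Section~\ref{sec:flat}, and Theorem~\ref{thm:ramsey} in Section~\ref{sec:ramsey}. Section~\ref{sec:rmk} discusses what remains open.

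\section{Random families of slabs}\label{sec:slabs}
In this section and the next, $n$ is sufficiently large and
\[\delta=1/n,\qquad L=\log n,\qquad m=n^{1/\gamma},\qquad \eta=m\delta .\]
Thus $\delta\le\eta\le1$. We write $X\lesssim Y$ if $X\le L^{C}Y$ for a constant $C=C(d,q)$. Since $(j+1-d)/j$ increases with $j$, we have
\begin{equation}\label{eq:exponents}
\delta^{-(j+1-d)}\le m^{j}\qquad\text{for } d\le j\le q-1 .
\end{equation}

Write a point of $\R^d$ as $z=(x,y)\in\R^{d-1}\times\R$, and put $\hat x=(1,x)\in\R^d$. We identify a vector $f\in\R^d$ with the affine function $f(x)=\langle f,\hat x\rangle$ on $\R^{d-1}$, and let
\[S_f=\{(x,y): |y-f(x)|\le\delta\}.\]
A tuple of points is \emph{flat} if it lies in $S_f$ for some $f$ with Lipschitz constant at most $\delta^{-2}$. For a tuple $(z_1,\dots,z_q)$ and a set $A\subseteq[q]=\{1,\dots,q\}$, write $z_A=(z_i)_{i\in A}$.

\begin{lemma}\label{lem:flat}
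Let $U\subseteq[0,1]^d$ be a measurable set with $\vol(U)\ge\eta$. There is a random flat tuple $(z_1,\dots,z_q)\in U^q$ such that, for every non-empty $A\subseteq[q]$, the law of $z_A$ has density $\lesssim m^{|A|-1}$ with respect to the uniform probability measure on $U^A$.
\end{lemma}

We postpone its proof and first show how it gives Theorem~\ref{thm:slabs}. We need the container theorem of Balogh, Morris and Samotij~\cite{BMS15} and of Saxton and Thomason~\cite{ST15}. The form below is \cite[Corollary 3.6]{ST15} with $\epsilon=1/3$. Here $\Delta_j(H)$ is the largest number of edges of a hypergraph $H$ that contain a given set of $j$ vertices.

\begin{theorem}[\cite{ST15}]\label{thm:containers}
For every $q\ge2$ there is $c\in(0,1)$ with the following property. Let $H$ be a $q$-uniform hypergraph on a set $W$ with average degree $D>0$. Suppose that $0<\theta\le c$ and $\Delta_j(H)\le c\,\theta^{j-1}D$ for $2\le j\le q$. Then there is a collection of at most $\exp(c^{-1}\theta|W|\log(1/\theta))$ subsets of $W$, each spanning at most $e(H)/3$ edges, such that every independent set of $H$ lies in one of them.
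\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:slabs}]
Cut $[0,1]^d$ into $N=n^{4d}$ cubes of side $\delta^4$, and let $V$ be the set of their centres. To $z=(x,y)\in V$ we attach the slab
\[B_z=\{f\in\R^d: |y-\langle f,\hat x\rangle|\le2\delta\}.\]
Let $\cH$ be the $q$-uniform hypergraph on $V$ whose edges are the $q$-sets with intersecting slabs. If a flat $q$-tuple meets $q$ different cubes, then their centres form an edge of $\cH$. Indeed, moving a point to the centre of its cube changes $y-f(x)$ by at most $\delta^4+\sqrt d\,\delta^2\le\delta$.

\begin{claim}\label{claim:step}
There is a constant $C$ such that, for every $W\subseteq V$ with $|W|\ge\eta N$, there are at most $\exp(L^Cm)$ subsets of $W$, each of size at most $(1-L^{-C})|W|$, such that every independent set of $\cH[W]$ lies in one of them.
\end{claim}
\begin{poc}
Put $s=|W|/m$, so that $s\ge\delta N\ge n$. Apply Lemma~\ref{lem:flat} to the union of the cubes with centres in $W$, and let $\sigma$ be the set of centres of the cubes met by the random tuple. There is a number $K$ with $1\le K\lesssim1$ such that
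\[\Pr(\sigma\supseteq J)\le \frac{Km^{j-1}}{|W|^{j}}=\frac{K}{|W|\,s^{j-1}}\qquad\text{for all }J\subseteq W\text{ with }|J|=j\in[q].\]
The probability that two of the points lie in the same cube is $\lesssim 1/s$. Hence $\sigma$ is an edge of $\cH[W]$ with probability at least $1/2$.

Keep each edge $e$ of $\cH[W]$ independently with probability $\Pr(\sigma=e)\,|W|s^{q-1}/K$, which is at most $1$. The expected number of edges kept is at least $|W|s^{q-1}/(2K)$, and the expected number containing a given $j$-set is at most $s^{q-j}$. For $j<q$ we have $s^{q-j}\ge n$, while there are only $n^{O(1)}$ sets of size $j$. By Chernoff's inequality, some outcome $H$ therefore satisfies
\[e(H)\ge\frac{|W|s^{q-1}}{4K}\qquad\text{and}\qquad \Delta_j(H)\le2s^{q-j}\quad\text{for all }j\in[q].\]
Its average degree $D$ is at least $s^{q-1}/(4K)$, so $\Delta_j(H)\le 8Ks^{1-j}D$. Thus Theorem~\ref{thm:containers} applies with $\theta=8K/(cs)$. The logarithm of the number of sets it provides is $\lesssim|W|/s=m$. Each of these sets omits at least
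\[\frac{2e(H)}{3\Delta_1(H)}\ge\frac{|W|}{12K}\]
vertices. Every independent set of $\cH[W]$ is independent in $H$, so the claim follows.
\end{poc}

Apply Claim~\ref{claim:step} to $V$, then to each resulting set that still has size at least $\eta N$, and so on. As $\eta\ge1/n$, this stops within $\lceil L^{C+1}\rceil$ rounds. We obtain a collection $\cC$ of subsets of $V$, each of size less than $\eta N$, such that $\log|\cC|\lesssim m$ and every independent set of $\cH$ lies in a member of $\cC$.

Now choose $n$ elements of $V$ independently and uniformly, and let $\cF$ consist of their slabs. Since $n^2=o(N)$, the elements are distinct with probability $1-o(1)$. We use twice that a binomial variable with mean at most $\lambda$ is at least $k\ge\lambda$ with probability at most $(e\lambda/k)^k$.

Let $p=\lceil e^2m+\log|\cC|\rceil$, so that $p\lesssim m$. A fixed member of $\cC$ contains at most $\eta n=m$ chosen elements in expectation. It contains $p$ or more with probability at most $e^{-p}=o(1/|\cC|)$. So, with probability $1-o(1)$, no $p$ chosen elements are independent in $\cH$. This is the second property.

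A point $f\in\R^d$ lies in $B_z$ for at most $4\delta n^4+1$ of the $n^4$ centres $z$ with a given $x$, and hence for at most $5\delta N$ centres in all. It lies in at least $L$ members of $\cF$ with probability at most $(5e/L)^L=o(N^{-d})$. The $2N$ hyperplanes bounding the slabs cut $\R^d$ into $O(N^d)$ faces, and it suffices to consider one point from each face. Thus the first property also holds with probability $1-o(1)$.
\end{proof}

\section{Flat tuples in a set of large volume}\label{sec:flat}
The difficulty in Lemma~\ref{lem:flat} is that $U$ may be clustered, so that all of its flat tuples contain points that are close together. We will choose $d$ points that are far from degenerate, and add the other $q-d$ points near the hyperplane they span. The next proposition limits how degenerate the added points can be. It is a crude small-ball estimate for determinants (see~\cite{Gre11,PP13} for stronger results of this kind), and we give a direct proof.

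\begin{proposition}\label{prop:det}
Let $1\le k\le\kappa\le d$. Let $v_1,\dots,v_k$ be independent random vectors in $[-2,2]^\kappa$ with a common density $g\le M$, where $M\le n^2$. Then, with probability $1-O(1/L)$,
\[|v_1\wedge\dots\wedge v_k|\ge L^{-2k}M^{-k/\kappa}.\]
\end{proposition}
\begin{proof}
Write $g=g_1\cdots g_\kappa$, where $g_i$ is the conditional density of the $i$-th coordinate given the earlier ones. Since $\Pr(g_i(v_s)<1/L)\le4/L$, with probability $1-O(1/L)$ all the numbers $g_i(v_s)$ are at least $1/L$. In that case they are all at most $ML^{\kappa}\le n^3$.

Fix an injection $\phi:[k]\to[\kappa]$. We claim that, with probability $1-O(1/L)$,
\begin{equation}\label{eq:minor}
|v_1\wedge\dots\wedge v_k|\ge\prod_{s=1}^k\frac{L^{-2}}{g_{\phi(s)}(v_s)}.
\end{equation}
Relabel the vectors so that $\phi$ is increasing. Let $D_s=\det(v_{a,\phi(b)})_{a,b\le s}$, and let $D_0=1$. Almost surely, $D_s=D_{s-1}\cdot(v_{s,\phi(s)}-\xi_s)$, where $\xi_s$ depends only on $v_1,\dots,v_{s-1}$ and the first $\phi(s)-1$ coordinates of $v_s$. Condition on these. The probability that both $g_{\phi(s)}(v_s)\le n^3$ and $|v_{s,\phi(s)}-\xi_s|\,g_{\phi(s)}(v_s)\le L^{-2}$ is at most
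\[\int_{-2}^2\min\Big\{n^3,\frac{L^{-2}}{|w-\xi_s|}\Big\}\,dw=O(1/L).\]
Since $|v_1\wedge\dots\wedge v_k|\ge|D_k|$, this proves~\eqref{eq:minor}.

With probability $1-O(1/L)$, inequality~\eqref{eq:minor} holds for every $\phi$. The geometric mean of its right-hand side over all $\phi$ is $L^{-2k}\prod_s g(v_s)^{-1/\kappa}\ge L^{-2k}M^{-k/\kappa}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
We begin by rescaling a part of $U$ so that it is not concentrated near a vertical hyperplane. This is a version of the two-ends reduction of Wolff~\cite{Wol95}. Below, $c_0,c_1,c_2$ are positive constants depending only on $d$.

\begin{claim}\label{claim:rescale}
There are a convex body $Q\subseteq[0,1]^{d-1}$ and an invertible affine map $T$ of $\R^{d-1}$, with Lipschitz constant $O(1/\delta)$, such that $T(Q)$ lies in the unit ball and the following hold. Let $U'=\{(Tx,y):(x,y)\in U,\ x\in Q\}$, and let $\mu$ be the uniform probability measure on $U'$.
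\begin{enumerate}[(a)]
\item $\vol(U\cap(Q\times\R))\ge e^{-2}\vol(U)$, and $\vol(U')=\Omega(\eta)$.
\item For every hyperplane $h$ of $\R^{d-1}$, we have $\mu\{(x,y):\mathrm{dist}(x,h)>c_0\}\ge1/(2L)$.
\end{enumerate}
\end{claim}
\begin{poc}
Let $\lambda$ be the law of $x$ for a uniformly random $(x,y)\in U$. Its density is at most $1/\delta$. Choose a convex body $Q\subseteq[0,1]^{d-1}$ that maximizes $\lambda(Q)/\vol(Q)^{1/L}$. The maximum exists by compactness, because the ratio is continuous and tends to $0$ with $\vol(Q)$. Comparison with the whole cube gives
\[\lambda(Q)\ge\vol(Q)^{1/L}\ge(\delta\lambda(Q))^{1/L}=e^{-1}\lambda(Q)^{1/L}.\]
Hence $\lambda(Q)\ge e^{-2}$ and $\vol(Q)\ge e^{-2}\delta$. In particular, $Q$ has width $\Omega(\delta)$ in every direction.

By John's theorem, choose $T$ so that $T(Q)$ lies between the balls of radii $1/d$ and $1$ about the origin. The width bound shows that $T$ has Lipschitz constant $O(1/\delta)$. Also $|\det T|=\Omega(1)$, which gives~(a).

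If $c_0$ is small enough, the points of $T(Q)$ within distance $c_0$ of $h$ form a convex set with at most half the volume of $T(Q)$. By the choice of $Q$, its preimage has $\lambda$-measure at most $2^{-1/L}\lambda(Q)\le(1-\frac1{2L})\lambda(Q)$. This gives~(b).
\end{poc}

It now suffices to find a random tuple in $(U')^q$ that lies in some $S_f$ with $|f|=O(1)$ and satisfies the required density bounds with respect to the powers of $\mu$. Its preimage in $U^q$ is then flat, because $f\circ T$ has Lipschitz constant $O(1/\delta)$. By~(a), the densities grow only by constant factors.

For $j\le d$ points $z_i=(x_i,y_i)\in U'$, define
\[[z_1,\dots,z_j]=|\hat x_1\wedge\dots\wedge\hat x_j|.\]
This is between $1$ and $\sqrt2$ times $|(x_2-x_1)\wedge\dots\wedge(x_j-x_1)|$. For $j=d$, a linear change of variables gives
\begin{equation}\label{eq:mult}
\vol\{f\in\R^d: z_1,\dots,z_d\in S_f\}=\frac{(2\delta)^d}{[z_1,\dots,z_d]}
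\end{equation}
whenever the denominator is positive.

Call $(z_1,\dots,z_d)$ a \emph{base} if $[z_1,\dots,z_d]\ge c_0^{d-1}$. Choosing the points one at a time and using~(b), we see that bases have $\mu^d$-measure at least $(2L)^{1-d}$. For a base, the matrix with rows $\hat x_i$ has least singular value at least $c_1$. Consequently, $|f|=O(1)$ whenever $S_f$ contains a base.

Call $f$ \emph{heavy} if $\mu(S_f)\ge\delta/L$. By~\eqref{eq:mult} and the bound $[z_1,\dots,z_d]\le2^d$,
\[\int_{\R^d}\mu^d\{\text{bases in }S_f\}\,df\ge\delta^d(2L)^{1-d}.\]
The integrand vanishes outside a ball of radius $O(1)$, so the functions that are not heavy contribute $O(\delta^dL^{-d})$. Therefore
\begin{equation}\label{eq:Z}
Z:=\int_{f\text{ heavy}}\mu^d\{\text{bases in }S_f\}\,df\ge\tfrac12\,\delta^d(2L)^{1-d}.
\end{equation}

We now define the random tuple. Choose $(f,z_1,\dots,z_d)$ according to the measure $Z^{-1}\,df\,d\mu^d$, restricted to the outcomes in which $f$ is heavy and $z_{[d]}$ is a base in $S_f$. Then choose $z_{d+1},\dots,z_q$ independently and uniformly from $U'\cap S_f$. Let $\rho_A$ be the density of $z_A$ with respect to $\mu^A$. If $k=|A\setminus[d]|$, then
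\begin{equation}\label{eq:rho}
\rho_A(z_A)=\frac1Z\int_{f\text{ heavy}}\ \int\frac{\mathbf 1\{z_{[d]}\text{ is a base, and }z_i\in S_f\text{ for all }i\in A\cup[d]\}}{\mu(S_f)^{k}}\prod_{i\in[d]\setminus A}d\mu(z_i)\,df .
\end{equation}

\begin{claim}\label{claim:density}
If $1\le|A|\le d$, then $\rho_A(z_A)\lesssim1/[z_A]$. If $|A|>d$ and $A'$ is a $d$-element set with $A\cap[d]\subseteq A'\subseteq A$, then $\rho_A(z_A)\lesssim\delta^{-(|A|-d)}/[z_{A'}]$.
\end{claim}
\begin{poc}
Let $|A|\le d$ and $[z_A]>0$. If $z_{[d]}$ is a base, then every proper linear subspace of $\R^d$ is at distance at least $c_1/\sqrt d$ from one of $\hat x_1,\dots,\hat x_d$. Adding such vectors one at a time to those indexed by $A$, we find $R\subseteq[d]\setminus A$ with
\[|R|=d-|A|\qquad\text{and}\qquad[z_{A\cup R}]\ge c_2[z_A].\]
In~\eqref{eq:rho}, replace the condition that $z_{[d]}$ is a base by this inequality, and sum over the at most $2^d$ choices of $R$. This can only increase the integral.

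For each $R$, exactly $k$ indices of $[d]$ lie outside $A\cup R$. The corresponding points are now only required to lie in $S_f$. Integrating over them produces a factor $\mu(S_f)^k$, which cancels the denominator. Next we integrate over $f$ using~\eqref{eq:mult}, and then over $z_R$. With~\eqref{eq:Z}, this gives
\[\rho_A(z_A)\le\frac{2^d(2\delta)^d}{Z\,c_2[z_A]}\lesssim\frac1{[z_A]}.\]
For the second statement, \eqref{eq:rho} and the heaviness of $f$ give $\rho_A(z_A)\le(L/\delta)^{|A|-d}\rho_{A'}(z_{A'})$.
\end{poc}

\begin{claim}\label{claim:volume}
There is a constant $C$ such that, with probability at least $1/2$,
\begin{equation}\label{eq:volume}
[z_A]\ge L^{-C}\eta^{\frac{|A|-1}{d-1}}\qquad\text{for all }A\subseteq[q]\text{ with }1\le|A|\le d.
\end{equation}
\end{claim}
\begin{poc}
Condition on $f$ and $z_{[d]}$. The set $U'\cap S_f$ has volume $\Omega(\eta\delta/L)$, and it meets each vertical line in a set of length at most $2\delta$. So $x_{d+1},\dots,x_q$ are independent points of the unit ball with a common Lebesgue density $O(L/\eta)$.

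Fix $A$ of size $j\le d$. Let $I=A\cap[d]$ if this is non-empty. Otherwise let $I$ consist of one element of $A$, and condition on that point as well. In both cases $[z_I]=\Omega(1)$. Put $t=|I|$. If $t=j$ there is nothing more to prove, so suppose $t<j$.

Take $i_0\in I$. Let $\pi$ be the orthogonal projection of $\R^{d-1}$ onto the $(d-t)$-dimensional subspace orthogonal to all $x_i-x_{i_0}$ with $i\in I$. The $j-t$ vectors $v_i=\pi(x_i-x_{i_0})$, $i\in A\setminus I$, are independent and have norm at most $2$. They have a common density $O(L/\eta)\le n^2$. By Proposition~\ref{prop:det}, with probability $1-O(1/L)$,
\[[z_A]\ge\frac{[z_I]}{\sqrt2}\,\Big|\bigwedge_{i\in A\setminus I}v_i\Big|\gtrsim\eta^{\frac{j-t}{d-t}}\ge\eta^{\frac{j-1}{d-1}}.\]
A union bound over $A$ finishes the proof.
\end{poc}

Finally, condition the tuple on~\eqref{eq:volume}. This at most doubles each density $\rho_A$. Let $j=|A|$. By Claim~\ref{claim:density}, the new density of $z_A$ is bounded as follows.
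\begin{itemize}
\item If $j\le d$, it is $\lesssim\eta^{-(j-1)/(d-1)}\le m^{j-1}$. Here we use $\eta=m\delta\ge m^{1-d}$, which is~\eqref{eq:exponents} for the exponent $d$.
\item If $d<j<q$, it is $\lesssim\delta^{-(j-d)}/\eta=\delta^{-(j+1-d)}/m\le m^{j-1}$, again by~\eqref{eq:exponents}.
\item If $j=q$, then $A'=[d]$ and $[z_{A'}]\ge c_0^{d-1}$, so it is $\lesssim\delta^{-(q-d)}=m^{q-1}$.
\end{itemize}
This proves the lemma.
\end{proof}

\section{The Ramsey problem}\label{sec:ramsey}
For the reader's convenience, we first include a proof of the known upper bound.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Pick a point in each non-empty intersection of members of $\cF$, and replace each member by the convex hull of the picked points it contains. In this way we may assume that the sets are compact. Take any probability distribution on $\cF$, and let $\beta$ be the maximum, over all points, of the probability that a random member contains that point. By linear programming duality, it suffices to prove $\beta=\Omega(p^{-\gamma})$.

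Draw $2pq$ members independently. Any $pq$ draws include $q$ equal members or $p$ different ones, and hence an intersecting $q$-tuple. So more than $pq$ of the $q$-tuples of draws are intersecting; otherwise we could delete one draw from each and keep $pq$ draws.

The lexicographically least point of a non-empty intersection of compact convex sets in $\R^d$ is also the least point of the intersection of at most $d$ of them~\cite[Lemma 8.1.2]{Mat02}. Thus $q$ independent draws are intersecting with probability at most $\binom qd\beta^{q-d}$. It follows that $pq\le(2pq)^q\binom qd\beta^{q-d}$, as needed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
(i) The claimed exponent is $1/(\gamma+1)$. Take $n$ convex sets, and let $p=\lceil n^{1/(\gamma+1)}\rceil$. If the $(p,q)$-condition fails, some $p$ of the sets have no intersecting $q$-tuple. If it holds, Proposition~\ref{prop:upper} gives a point in $\Omega(n/p^\gamma)=\Omega(p)$ of the sets. This proves the lower bound.

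For the upper bound, take $n_0=\lceil n^{\gamma/(\gamma+1)}\rceil$ slabs from Theorem~\ref{thm:slabs}, and make $\lceil n/n_0\rceil$ copies of each. The copies can be made distinct by intersecting them with large balls of different radii. A subfamily with no intersecting $q$-tuple uses fewer than $n_0^{1/\gamma}(\log n_0)^C$ slabs, each fewer than $q$ times. A subfamily of size at least $q$ in which all $q$-tuples are intersecting has a common point by Helly's theorem, so its size is at most $\lceil n/n_0\rceil\log n_0$. Both bounds are $n^{1/(\gamma+1)}(\log n)^{O(1)}$.

(ii) We encode the signs of divided differences, whose Ramsey properties were studied by Eli\'a\v{s} and Matou\v{s}ek~\cite{EM13}. By taking products with $\R^{d-q}$, we may assume $d=q$. We may also assume $n=2^k$. For $0\le i<n$ with binary digits $i_1,\dots,i_k$, the most significant first, put $y_i=\sum_s i_s\varepsilon^s$, where $\varepsilon>0$ is small. Identify $\R^q$ with the space of polynomials of degree less than $q$, and consider the convex sets
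\[F_i=\{P: P(i)=y_i,\text{ and the coefficient of }x^{q-1}\text{ in }P\text{ is non-negative}\}.\]

Take $q$ indices. Let $s$ be the first position in which their digits do not all agree, and let $b$ of them have the digit $1$ there. These are the $b$ largest indices. The polynomial interpolating the values $y_i$ is a constant plus $\varepsilon^s(P_0+O(\varepsilon))$, where $P_0$ takes the value $1$ at the $b$ largest indices and $0$ at the others.

By Rolle's theorem, $P_0'$ has $q-b-1$ roots between the smaller indices and $b-1$ roots between the larger ones. As $P_0'$ is non-zero and has degree at most $q-2$, these are all its roots, and they are simple. So $P_0'$ is positive between the two groups, and its coefficient of $x^{q-2}$ has sign $(-1)^{b-1}$. Thus, for small $\varepsilon$, the $q$ sets are intersecting exactly when $b$ is odd.

A set of indices with at least $q-1$ elements in each half of a dyadic interval contains a $q$-tuple with $b=1$ and one with $b=2$. Hence a $q$-homogeneous subfamily has at most $q-2$ indices in one of the two halves of every dyadic interval. By induction on $k$, its size is at most $(q-2)k+1$.
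\end{proof}

\section{Concluding remarks}\label{sec:rmk}
\subsection{Arbitrary convex sets}
We have not determined the exponent of $\HD_d(p,q)$ itself, which lies between $\gamma$ and $a_d\gamma$. By Corollary~\ref{cor:tight}, families that need $p^{\gamma+\Omega(1)}$ points must have a polynomial gap between $\tau$ and $\tau^*$. For large $q$ the exponent $\gamma$ is close to $1$, and lower bounds for weak $\varepsilon$-nets can be stronger than Theorem~\ref{thm:main}. For $q=d+1$ they cannot, which suggests the following.

\begin{question}
Is $\HD_d(p,d+1)=p^{d+o(1)}$?
\end{question}

\subsection{Cartesian products}
Let $M_t(d;p)$ be the largest piercing number of a family with the $(p,d+1)$-condition whose members are Cartesian products of $t$ convex sets in $\R^d$. Chakraborti et al.~\cite{CKKKL21} proved $M_t(d;p)\le\HD_d(p,d+1)^t$ and asked for the true order. For boxes, that is, for $d=1$, K\'arolyi~\cite{Kar91} proved $M_t(1;p)=O_t(p\log^{t-1}p)$. Theorem~\ref{thm:main} gives $M_t(d;p)\ge p^{d-o(1)}$ for all $t$ and $d\ge2$.

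\begin{question}
For fixed $d\ge2$, is $M_t(d;p)=O_t(p^{a})$ for an exponent $a$ that does not depend on $t$?
\end{question}

\begin{thebibliography}{99}\small
\bibitem{AK92} N. Alon and D. J. Kleitman. Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem. \emph{Adv. Math.} 96, 1992.
\bibitem{BMS15} J. Balogh, R. Morris and W. Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.} 28, 2015.
\bibitem{BS18} J. Balogh and J. Solymosi. On the number of points in general position in the plane. \emph{Discrete Anal.} 2018:16.
\bibitem{BK22} I. B\'ar\'any and G. Kalai. Helly-type problems. \emph{Bull. Amer. Math. Soc.} 59, 2022. Section numbers refer to arXiv:2108.08804.
\bibitem{BBZ26} S. Bhore, R. Browne and D. W. Zheng. Strong lower bounds for weak epsilon-nets. arXiv:2610.40982, 2026.
\bibitem{BMN11} B. Bukh, J. Matou\v{s}ek and G. Nivasch. Lower bounds for weak epsilon-nets and stair-convexity. \emph{Israel J. Math.} 182, 2011.
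\bibitem{CKKKL21} D. Chakraborti, J. Kim, J. Kim, M. Kim and H. Liu. Fractional Helly theorem for Cartesian products of convex sets. arXiv:2108.09962, 2021.
\bibitem{CLNZ23} Y. Chen, X. Liu, J. Nie and J. Zeng. Random Tur\'an and counting results for general position sets over finite fields. Preprint, 2023.
\bibitem{EM13} M. Eli\'a\v{s} and J. Matou\v{s}ek. Higher-order Erd\H{o}s--Szekeres theorems. \emph{Adv. Math.} 244, 2013.
\bibitem{Gre11} P. T. Gressman. On multilinear determinant functionals. \emph{Proc. Amer. Math. Soc.} 139, 2011.
\bibitem{HD57} H. Hadwiger and H. Debrunner. \"Uber eine Variante zum Hellyschen Satz. \emph{Arch. Math.} 8, 1957.
\bibitem{HW87} D. Haussler and E. Welzl. $\varepsilon$-nets and simplex range queries. \emph{Discrete Comput. Geom.} 2, 1987.
\bibitem{Kal84} G. Kalai. Intersection patterns of convex sets. \emph{Israel J. Math.} 48, 1984.
\bibitem{Kar91} Gy. K\'arolyi. On point covers of parallel rectangles. \emph{Period. Math. Hungar.} 23, 1991.
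\bibitem{KL79} M. Katchalski and A. Liu. A problem of geometry in $\R^n$. \emph{Proc. Amer. Math. Soc.} 75, 1979.
\bibitem{KS21} C. Keller and S. Smorodinsky. A new lower bound on Hadwiger--Debrunner numbers in the plane. \emph{Israel J. Math.} 244, 2021.
\bibitem{KST18} C. Keller, S. Smorodinsky and G. Tardos. Improved bounds on the Hadwiger--Debrunner numbers. \emph{Israel J. Math.} 225, 2018.
\bibitem{Mat02} J. Matou\v{s}ek. \emph{Lectures on Discrete Geometry}. Springer, 2002.
\bibitem{PP13} G. Paouris and P. Pivovarov. Small-ball probabilities for the volume of random convex sets. \emph{Discrete Comput. Geom.} 49, 2013.
\bibitem{Rub21} N. Rubin. Stronger bounds for weak epsilon-nets in higher dimensions. \emph{Proc. 53rd ACM Symposium on Theory of Computing}, 2021.
\bibitem{Rub22} N. Rubin. An improved bound for weak epsilon-nets in the plane. \emph{J. ACM} 69, 2022.
\bibitem{ST15} D. Saxton and A. Thomason. Hypergraph containers. \emph{Invent. Math.} 201, 2015.
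\bibitem{SZ23} A. Suk and J. Zeng. On higher dimensional point sets in general position. \emph{Proc. 39th Symposium on Computational Geometry}, 2023.
\bibitem{Wol95} T. Wolff. An improved bound for Kakeya type maximal functions. \emph{Rev. Mat. Iberoamericana} 11, 1995.
\end{thebibliography}
\end{document}
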